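\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cH}{\mathcal{H}^{d-1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

\begin{document}

\title[Mean curvature flow of regular clusters]
{Existence and weak-strong uniqueness for the mean curvature flow of regular clusters}
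\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove short-time existence and weak-strong uniqueness for the multiphase mean curvature flow of regular clusters, in every dimension and for any number of phases. In three dimensions this includes clusters whose triple lines meet at quadruple points. The initial cluster only has to be of class $C^{1,\alpha}$ and satisfy Herring's angle condition. For all admissible surface tensions, uniqueness holds among BV and varifold solutions and comes with a stability estimate. This extends the uniqueness theorem of Hensel and Laux [arXiv:2108.01733] for double bubbles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In multiphase mean curvature flow (MCF), the interfaces of a partition move with normal velocity equal to their mean curvature, and surface tensions balance wherever three of them meet. This is the basic model for grain growth. A three-dimensional polycrystal contains, besides interfaces and triple lines, quadruple points at which four grains meet. For equal surface tensions, these are exactly the local structures of area-minimizing clusters~\cite{Taylor}.

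\medskip

Strong solutions were constructed by Bronsard and Reitich~\cite{BR} for planar networks. In higher dimensions they were constructed by Freire~\cite{Freire}, by Depner, Garcke, and Kohsaka~\cite{DGK}, and by Schulze and White~\cite{SW}, always for clusters in which at most three phases meet. Weak solutions are not subject to this restriction. We mention the conditional existence of BV solutions~\cite{LO}, the global varifold solutions of Kim, Stuvard, and Tonegawa~\cite{KT,ST}, and the recent phase-field construction of Brakke flows by Laux and Takasao~\cite{LT}.

\medskip

Fischer, Hensel, Laux, and Simon~\cite{FHLS} connected the two theories by means of gradient-flow calibrations, a dynamic version of the paired calibrations of Lawlor and Morgan~\cite{LM}. They proved weak-strong uniqueness for planar networks; see~\cite{FHMM} for stability past circular topology changes. Hensel and Laux~\cite{HL} treated double bubbles in~$\R^3$ and noted that their method applies to clusters with only triple lines. For clusters with quadruple points they left open both weak-strong uniqueness and the short-time existence of strong solutions. We are not aware of a subsequent solution of either problem.

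\medskip

The present work solves both problems, in all dimensions. The main obstacle is that one cannot expect bounded curvature at a quadruple point, see Remark~\ref{rem:exponent}; the same difficulty arises for static clusters in~\cite{MN}. A gradient-flow calibration in the sense of~\cite{FHLS,HL} is a Lipschitz extension of the normals, so it can only exist if the curvature is bounded.

\medskip

We keep the relative energy strategy of~\cite{FHLS}, but use a cruder calibration, which is not matched to first order at any junction. Its defect is added to the relative energy as a bulk term, and is then controlled by a Hardy inequality for partitions of finite perimeter. Existence rests on a Schauder theory for the linearized flow on the model cones. The required spectral gap comes from a count: the cone with $k+1$ phases has $k(k+1)/2$ sheets, and this is also the dimension of the group of rigid motions of~$\R^k$.

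\section{Main results}

Throughout, $d\geq2$ is the dimension, $P\geq2$ is the number of phases, and $\sigma_{ij}=\sigma_{ji}>0$, $i\neq j$, are the surface tensions. Regular clusters, weak solutions, and strong solutions are defined in Subsection~\ref{sec:def}. Weak solutions include BV solutions. Condition~\eqref{eq:N} below holds automatically if $\sigma$ is admissible in the sense of~\cite{FHLS,HL}, in particular for equal surface tensions.

\begin{theorem}\label{thm:main}
\emph{i)} Every regular cluster in $\R^d$ is the initial value of a strong solution on some interval $[0,T]$, $T>0$.

\emph{ii)} Let $\bar\chi$ be a weak solution on an arbitrary interval $[0,T]$, with initial energy $E[\bar\chi(0)]$. Assume that $t\mapsto E[\bar\chi(t)]$ is continuous and that, for each $t<T$, the partition $\bar\chi(t)$ is a regular cluster satisfying~\eqref{eq:N}. Then every weak solution with the same initial partition and initial energy coincides with $\bar\chi$ on $[0,T]$, and its excess varifold vanishes for almost every time.

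In particular, under~\eqref{eq:N} the solution from \emph{i)} is the only weak solution with its initial data.
\end{theorem}

\begin{proof}
Part i) is contained in Theorem~\ref{thm:ex}, which also shows that ii) applies to strong solutions. For ii), let $\chi$ be a second weak solution, and let $\Lambda,\bar\Lambda$ be the functions~\eqref{eq:Lambda} of $\chi,\bar\chi$. By continuity there is a largest $t_*$ such that $\chi=\bar\chi$ and $\Lambda=\bar\Lambda=E[\bar\chi]$ on $[0,t_*]$. Suppose $t_*<T$. On $[t_*,T]$, both flows are weak solutions with initial partition $\bar\chi(t_*)$ and initial energy $E[\bar\chi(t_*)]$. Compare each of them, by Theorem~\ref{thm:stab}~ii), with a strong solution starting from $\bar\chi(t_*)$. It follows that $\chi=\bar\chi$ and $\Lambda=\bar\Lambda=E[\bar\chi]$ for some time after $t_*$, a contradiction. Hence $t_*=T$, and the excess varifold vanishes by~\eqref{eq:Lambda}.
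\end{proof}

Part ii) requires no curvature bounds and no higher-order compatibility conditions. It contains the uniqueness statement of~\cite[Theorem~1]{HL}, see Remark~\ref{rem:local}. Theorem~\ref{thm:main} also shows that the flow of~\cite{ST}, started from a regular cluster, is unique and remains regular for a short time, including at its quadruple points. We make no claim about junctions other than the simplicial ones of Definition~\ref{def:cluster}, or about initial data which violate Herring's condition.

\subsection{Existence of strong solutions}

\begin{theorem}[Short-time existence]\label{thm:ex}
There is $\alpha_0=\alpha_0(\sigma)\in(0,1]$ such that every regular cluster of class $C^{1,\alpha}$, $0<\alpha<\alpha_0$, is the initial value of a strong solution with exponent $\alpha$ on some interval $[0,T]$. Every strong solution is a BV solution with continuous energy.
\end{theorem}

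Since one may always decrease $\alpha$, this covers all regular clusters.

\begin{remark}\label{rem:exponent}
For equal surface tensions in $\R^3$, the proof allows every $\alpha<\gamma-1$, where $\gamma=\pi/\arccos(-\frac13)\approx1.644$. This is optimal for the linearized problem. Indeed, the six sheets of the tetrahedral cone are sectors $\{0\le\varphi\le\pi/\gamma\}$. The functions $c_{ij}r^\gamma\cos(\gamma\varphi)$ are harmonic and have zero conormal derivative. The remaining junction condition~\eqref{eq:cocycle} imposes only four linear constraints on the six numbers $c_{ij}$. Thus there are stationary solutions with unbounded second derivatives.
\end{remark}

\subsection{Weak-strong uniqueness and stability of evolutions}
A weak solution could try to nucleate a phase at a junction where that phase is absent. We exclude this by the following condition on a cluster:
\begin{equation}\label{eq:N}\tag{N}
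\begin{gathered}
\text{for each junction $A$ there are $q^A_1,\dots,q^A_P\in\R^{|A|-1}$ such that, for $i\ne j$,}\\
|q^A_i-q^A_j|=\sigma_{ij}\ \text{ if } i,j\in A,\qquad |q^A_i-q^A_j|<\sigma_{ij}\ \text{ otherwise}.
\end{gathered}
\end{equation}
In~\cite{FHLS,HL}, $\sigma$ is called admissible if $\sigma_{ij}=|q_i-q_j|$ for a non-degenerate simplex $(q_1,\dots,q_P)$. Then~\eqref{eq:N} follows, as in~\cite{FHLS}, by projecting the simplex orthogonally onto the affine hull of $(q_i)_{i\in A}$.

Let $\bar\chi$ be a strong solution and $\chi$ a weak solution. With the notation of Subsection~\ref{sec:def}, and for scales $\eta_0,\ell>0$, we define the tilt excess and the bulk error by
\begin{equation}\label{eq:TB}
\cT:=\int\theta^2\dd\mu^\chi,\qquad
\cB:=\frac1\ell\sum_i\int\chi_i\frac{b_i}{b_i+\ell}\dd x .
\end{equation}
Here, on $I_{ij}$, we set $\theta:=|n_{ij}-N_{ij}|$ where $b_{ij}\le\eta_0$ and $\theta:=1$ elsewhere. The functions $b_i$, $b_{ij}$, $N_{ij}$ are those of the strong solution.

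\begin{theorem}[Quantitative stability]\label{thm:stab}
Let $\bar\chi$ be a strong solution with exponent $\alpha$ on $[0,T]$ which satisfies~\eqref{eq:N}. There are $\eta_0,\ell_0,C>0$ such that the following holds for every weak solution $\chi$ on $[0,T]$. Put $\ell(t):=\min\{\sqrt t,\ell_0\}$ and
\[
\cD(t):=\big(\Lambda(t)-E[\chi(t)]\big)+\cT(t)+\ell(t)^{\alpha/2}\cB(t).
\]
\begin{itemize}
\item[i)] We have $\cD(t)\le C\cD(s)$ for all $0<s\le t\le T$.
\item[ii)] If $\epsilon:=(E_0-E[\bar\chi(0)])_++\|\chi(0)-\bar\chi(0)\|_{L^1}^{\alpha/2}\le1$, then
\[
\sup_{t\in[0,T]}\|\chi(t)-\bar\chi(t)\|_{L^1}^2\le C\epsilon .
\]
If $\epsilon=0$, then $\cD\equiv0$.
\item[iii)] If the bounds~\eqref{eq:strong} hold with $\ell\equiv1$, one may use $\ell\equiv\ell_0$ in $\cD$, and then \emph{i)} holds also for $s=0$.
\end{itemize}
\end{theorem}

\subsection{Definition of regular clusters and of their evolutions}\label{sec:def}
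For $f=(f_1,\dots,f_P)\colon\R^d\to\R^P$ and $A\subset\{1,\dots,P\}$ we write
\begin{gather*}
f_{ij}:=f_i-f_j,\qquad b_i:=f_i-\min_jf_j,\qquad b_{ij}:=b_i+b_j,\\
\bar\Omega_i:=\{f_i<f_j\text{ for all }j\ne i\},\qquad \Sigma_A:=\{b_i=0\text{ for all }i\in A\}.
\end{gather*}
The \emph{sheets} $\Sigma_{ij}$ form the set $\Sigma:=\bigcup_{i<j}\Sigma_{ij}$. A \emph{junction} is a set $A$ with $|A|\ge2$ and $\Sigma_A\neq\emptyset$. We denote by $\delta_3(x)$ and $\delta_4(x)$ the third and fourth smallest of the numbers $b_1(x),\dots,b_P(x)$, with value $\infty$ if there are too few phases. Thus $S:=\{\delta_4=0\}$ is the set where at least four phases meet.

\begin{definition}[Regular cluster]\label{def:cluster}
A $C^1$ map $f$ is \emph{transversal} if it is constant outside a ball, with $f_P<f_i$ there for $i<P$, and if the vectors $(\nabla f_i(x))_{i\in A}$ are affinely independent whenever $x\in\Sigma_A$. We put $N_{ij}:=\nabla f_{ij}/|\nabla f_{ij}|$ near $\Sigma_{ij}$.

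A \emph{regular cluster} is the partition $(\bar\Omega_1,\dots,\bar\Omega_P)$ of a transversal map of class $C^{1,\alpha}$, for some $\alpha\in(0,1)$, which satisfies Herring's condition
\begin{equation}\label{eq:Herring}
\sigma_{ij}N_{ij}+\sigma_{jk}N_{jk}+\sigma_{ki}N_{ki}=0\quad\text{on each }\Sigma_{ijk}.
\end{equation}
\end{definition}

On $\Sigma_{ijk}$, the only linear relation between $\nabla f_{ij},\nabla f_{jk},\nabla f_{ki}$ is that their sum vanishes. Hence~\eqref{eq:Herring} is equivalent to the following statement:
\begin{equation}\label{eq:Gamma}
\text{on each $\Sigma_A$, the number }\Gamma_{ij}:=|\nabla f_{ij}|^2/\sigma_{ij}^2\text{ is the same for all pairs in $A$.}
\end{equation}

\begin{remark}\label{rem:local}
It suffices to find $f$ locally. If $f$ and $f'$ describe the same partition near $x\in\Sigma_A$, then $\nabla f'_{ij}(x)$ is a positive multiple of $\nabla f_{ij}(x)$ for $i,j\in A$. By the linear relation just mentioned, the factor does not depend on the pair. So local maps can be glued by a partition of unity.

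For example, near a triple line of a double bubble as in~\cite{HL}, choose coordinates $(y_1,y_2,z)$ in which $\bar\Omega_1=\{y_1,y_2<0\}$ and $\Sigma_{12}\subset\{y_1=0\}$. The third sheet lies in a graph $\{y_1=\phi(y_2,z)\}$ with $\phi(0,z)=0$ and $\partial_{y_2}\phi>0$. One takes $f_{12}=y_1$ and $f_{13}=\phi$.
\end{remark}

Let $\chi=(\chi_1,\dots,\chi_P)$ be the indicator functions of a partition $(\Omega_1,\dots,\Omega_P)$ into sets of finite perimeter. We always assume $\chi_i\in L^1$ for $i<P$. Put $I_{ij}:=\partial^*\Omega_i\cap\partial^*\Omega_j$, let $n_{ij}$ be the normal pointing from $\Omega_i$ into $\Omega_j$, and set
\[
\mu^\chi:=\sum_{i<j}\sigma_{ij}\cH\llcorner I_{ij},\qquad E[\chi]:=\mu^\chi(\R^d).
\]
The rectifiable varifold with mass measure $\mu^\chi$ is denoted by $\cV^\chi$. In integrals with respect to $\mu^\chi$, the indices $i,j$ refer to the interface on which the point lies, and $n=n_{ij}$.

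\begin{definition}[Weak solution]\label{def:weak}
A \emph{weak solution} on $[0,T]$ with initial energy $E_0$ is an $L^1$-continuous family of partitions $\chi(t)$, together with measurable families of velocities $V_{ij}=-V_{ji}$, $(d{-}1)$-varifolds $\cV'_t$ (the \emph{excess varifold}), and vector fields $H$, subject to the following conditions. Write $\cV_t:=\cV^{\chi(t)}+\cV_t'$, with mass measure $\mu_t$.
\begin{itemize}
\item[i)] For all $\phi\in C^1_{\mathrm{cpt}}(\R^d\times[0,T])$ and all $s<t$,
\begin{equation}\label{eq:transport}
\int\chi_i\phi\dd x\,\Big|_s^t=\int_s^t\Big(\int\chi_i\partial_t\phi\dd x+\sum_{j\ne i}\int_{I_{ij}}V_{ij}\phi\dd\cH\Big)\dd t'.
\end{equation}
\item[ii)] For a.e.\ $t$, the field $H$ is parallel to $n_{ij}$ a.e.\ on $I_{ij}$, and
\begin{equation}\label{eq:firstvar}
\int\Div^{\mathrm{tan}}X\dd\cV_t=-\int H\cdot X\dd\mu_t\quad\text{for all }X\in C^1_{\mathrm{cpt}}(\R^d;\R^d).
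\end{equation}
\item[iii)] For a.e.\ $t$,
\begin{equation}\label{eq:Lambda}
\mu_t(\R^d)\le\Lambda(t):=E_0-\frac12\int_0^t\Big(\int V_{ij}^2\dd\mu^{\chi}+\int|H|^2\dd\mu_{t'}\Big)\dd t' .
\end{equation}
\end{itemize}
\end{definition}

By lower semicontinuity, $E[\chi(t)]\le\Lambda(t)$ for every $t$. The De Giorgi form of~\eqref{eq:Lambda} is borrowed from~\cite{HL2}. BV solutions~\cite[Definition~13]{FHLS} are the case $\cV'=0$, $H=V_{ij}n_{ij}$, $E_0=E[\chi(0)]$.

For $\sigma\equiv1$, the flows constructed in~\cite[Theorem~A and Section~2.3]{ST} from a regular cluster are weak solutions as well. They consist of integral varifolds with $\mu_t\ge\mu^{\chi(t)}$, they satisfy~\eqref{eq:transport} with $V_{ij}=H\cdot n_{ij}$, and $\mu_t(\R^d)+\int_0^t\int|H|^2\dd\mu\dd t'\le E[\chi(0)]$. Their mean curvature is normal by~\cite[5.8]{Brakke}.

\begin{definition}[Strong solution]\label{def:strong}
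Let $\hat f$ be a smooth transversal map. Let $\Phi(\cdot,t)$, $t\in[0,T]$, be diffeomorphisms of $\R^d$ which equal the identity outside a fixed ball, with $\Phi$ and $\nabla\Phi$ continuous in $(x,t)$. Put $\ell:=\min\{\sqrt t,1\}$ and $\rho:=\min\{\delta_4,\ell\}$, where $\delta_4$ belongs to $\hat f$. Assume that, for some $\alpha\in(0,1)$,
\begin{equation}\label{eq:strong}
\begin{aligned}
{}[\nabla\Phi(\cdot,t)]_{C^\alpha}+\ell^2[\partial_t\nabla\Phi(\cdot,t)]_{C^\alpha}&\le C,\\
\ell^2|\partial_t\nabla^m\Phi|+\ell^4|\partial_t^2\nabla^m\Phi|&\le C\ell^{1+\alpha-m},&&m=0,1,\\
|\nabla^m\Phi|+\ell^2|\partial_t\nabla^m\Phi|&\le C\rho^{1+\alpha-m},&&m=2,3.
\end{aligned}
\end{equation}
The derivatives in the second line are required to be continuous for $t>0$, and those in the third line where $\rho>0$. Set $f:=\hat f\circ\Phi^{-1}$ and $B:=\partial_t\Phi\circ\Phi^{-1}$. The partitions $\bar\chi(t)$ of $f(\cdot,t)$ form a \emph{strong solution with exponent $\alpha$} if~\eqref{eq:Herring} holds for all $t$ and
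\begin{equation}\label{eq:MCF}
B\cdot N_{ij}+\Div N_{ij}=0\quad\text{on }\Sigma_{ij}(t)\setminus S(t),\ t>0 .
\end{equation}
\end{definition}

\subsection{Notation}
We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if also $b\lesssim a$. Constants may depend on $d,P,\sigma,\alpha$ and on the given cluster or strong solution. They never depend on the weak solution or on the scale $\ell$. We use $(\nabla B)_{ab}=\partial_bB_a$ and $Q_r(x,t)=B_r(x)\times(t-r^2,t]$. The symbol $C^{m+\alpha}$ denotes the parabolic H\"older space, in which a time derivative counts as two space derivatives.

\section{A Hardy inequality for partitions}\label{sec:Hardy}

In this section $f$ is a fixed smooth transversal map. By compactness there are $\eta_0\in(0,1]$, finitely many bounded open sets $O_\nu$, and junctions $A_\nu$ with the following properties.
\begin{itemize}
\item The sets $O_\nu$ cover $K:=\{\min_{i<j}b_{ij}\le\eta_0\}$.
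\item On $O_\nu$ we have $b_m>\eta_0$ for $m\notin A_\nu$.
\item For $j\in A_\nu$, the functions $f_{kj}$, $k\in A_\nu\setminus\{j\}$, are part of a smooth coordinate system near $\overline{O_\nu}$.
\end{itemize}
Fix $\psi_\nu\in C^\infty_{\mathrm{cpt}}(O_\nu;[0,1])$ with $\sum_\nu\psi_\nu=1$ on $K$. After decreasing $\eta_0$, these coordinates also show that for $|A|\ge2$,
\begin{equation}\label{eq:dist}
\dist(x,\Sigma_A)\lesssim\max_{i\in A}b_i(x)\quad\text{whenever }\max_{i\in A}b_i(x)\le\eta_0 .
\end{equation}

For $\ell\in(0,1]$, $\rho=\min\{\delta_4,\ell\}$, and $b>0$, we introduce the $x$-dependent weights
\[
\gamma(b):=\frac{b}{b+\rho}+\frac{b^2}{(b+\delta_3)^2},\qquad
W(b):=\rho^{\alpha-1}\gamma(b),\qquad w(b):=b(b+\rho)^{\alpha-1}\gamma(b),
\]
and set them to zero for $b=0$. They are increasing and doubling in $b$, and
\begin{equation}\label{eq:w}
w(b)\le b^\alpha\gamma(b)\le 2b^\alpha,\qquad \ell^\alpha\frac{b^2}{(b+\ell)^2}\le\min\{w(b),\ell^\alpha\}.
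\end{equation}
For a partition $\chi$, define $\cT,\cB$ by~\eqref{eq:TB} and put $\cW:=\sum_i\int\chi_iW(b_i)\dd x$. This is finite since $\rho^{\alpha-1}$ is locally integrable.

\begin{proposition}\label{prop:Hardy}
For all sufficiently small $\ell$, all $\tau\in(0,1]$, and all partitions $\chi$ of finite energy,
\begin{align}
\int\min\{w(b_{ij}),\tau\}\dd\mu^\chi&\lesssim\tau\cT+\cW,\label{eq:H1}\\
\cW&\lesssim\ell^\alpha(\cT+\cB).\label{eq:H2}
\end{align}
\end{proposition}

The idea is that each $\bar\Omega_i$ is locally an orthant. A set whose normals are close to those of an orthant is almost monotone in each coordinate direction. Therefore the phases can be treated one at a time.

\begin{proof}
We assume $3\ell<\eta_0$.

\textit{Step 1: Proof of~\eqref{eq:H1}.}
Fix $i$ and let $\Theta:=\min\{w(b_i),\tau\}$. Since $w(b_{ij})\lesssim w(b_i)+w(b_j)$, it suffices to estimate $\int_{\partial^*\Omega_i}\Theta\dd\cH$. The function $\Theta$ is continuous and in $W^{1,1}_{\mathrm{loc}}$. Because $b_i,\rho,\delta_3$ are Lipschitz and $b_i$ is bounded,
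\[
\Theta+|\nabla\Theta|\lesssim w(b_i)/b_i\le W(b_i).
\]
Outside $K$, and in $O_\nu$ if $i\notin A_\nu$, we have $\theta=1$ on $\partial^*\Omega_i$, so that $\Theta\le\tau\theta^2$. If $i\in A_\nu$, choose a smooth vector field $a$ with $a\cdot\nabla f_{im}=1$ on $O_\nu$ for all $m\in A_\nu\setminus\{i\}$. The outer normal $n$ of $\Omega_i$ then satisfies $a\cdot n\ge c-C\theta^2$ in $O_\nu$. By the Gauss--Green formula,
\[
c\int_{\partial^*\Omega_i}\psi_\nu\Theta\dd\cH\le\int\chi_i\Div(\psi_\nu\Theta a)\dd x+C\tau\cT\lesssim\cW+\tau\cT.
\]

\textit{Step 2: Almost monotonicity.}
Write $\hat b:=\min\{b,\ell\}$ and $v(b):=\hat b(\hat b+\rho)^{\alpha-1}$. Since $\hat b+\rho\le2\ell$,
\begin{equation}\label{eq:v}
v(b)\lesssim\ell W(b),\qquad v(b)^2\lesssim\ell^\alpha\min\{w(b),\ell^\alpha\}.
\end{equation}
Set $J:=\ell\cW+\sum_i\int_{\partial^*\Omega_i}v(b_i)\theta\dd\cH$.

Fix $\nu$, $j\in A_\nu$, and $i\ne j$, and abbreviate $b:=b_i$. On $G:=\bar\Omega_j\cap O_\nu$ we use coordinates $y$ which include $b_k=f_{kj}$ for $k\in A_\nu\setminus\{j\}$. Then $G$ is the part of the chart where all these $b_k$ are positive. Let $k\in A_\nu\setminus\{i,j\}$, and let $\partial_k$ be the derivative with respect to $b_k$. Note that $\partial_k\hat b=0$: either $b$ is another coordinate, or $i\notin A_\nu$ and $\hat b=\ell$.

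Let $X$ be a Borel function on $G$ with $0\le X\lesssim v(b)$ which is absolutely continuous in $b_k$, vanishes at $b_k=0$, and has $\partial_kX\in L^1$. We claim that
\begin{equation}\label{eq:mono}
\int_G\chi_i\psi_\nu\,\partial_kX\dd y\le CJ .
\end{equation}
By one-dimensional slicing~\cite[Section~3.11]{AFP},
\[
\int_G\chi_i\,\partial_k(\psi_\nu X)\dd y=\int_{\partial^*\Omega_i\cap G}\psi_\nu X\,n^k\dd\cH,
\]
where $n^k$ is the $b_k$-component of the outer normal, computed in the coordinates $y$. If $i,m\in A_\nu$, then $\partial_kf_{im}\in\{0,-1\}$, and hence $n^k\le C\theta$ on $I_{im}$. On all other parts of $\partial^*\Omega_i$ we have $\theta=1$, and the same inequality holds. The term $X\partial_k\psi_\nu$ is bounded by $C\ell W(b)$. This proves~\eqref{eq:mono}.

In what follows, $W=W_1+W_2$ is the splitting given by the two terms of $\gamma$. Moreover, $\zeta$ is a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$.

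\textit{Step 3: Estimate of $W_1$.}
Where $\delta_4\ge\ell$, we have $W_1(b)=\ell^{\alpha-1}b/(b+\ell)$, which contributes at most $\ell^\alpha\cB$. At a point of $G$ with $\delta_4<\ell$, there are distinct $k,l\in A_\nu\setminus\{i,j\}$ with $R:=b_k+b_l\le2\delta_4$. There,
\[
W_1(b)\lesssim\varphi\,1_{\{R\le2\ell\}},\qquad\varphi:=R^{\alpha-1}\frac{\hat b}{\hat b+R}.
\]
Now fix such a pair $k,l$. Throughout $G$ we have $\rho\le\hat b+R$, and therefore $R\varphi\lesssim v(b)$. So~\eqref{eq:mono} applies to $X_k:=\zeta(R/\ell)\varphi b_k$ and to $X_l:=\zeta(R/\ell)\varphi b_l$. Since $R\partial_R\varphi\ge(\alpha-2)\varphi$,
\[
\partial_kX_k+\partial_lX_l\ge\alpha\varphi\,1_{\{R\le2\ell\}}-C\ell^{\alpha-2}\hat b .
\]
Summing over the pairs $k,l$ gives
\begin{equation}\label{eq:W1}
\int_G\chi_i\psi_\nu W_1(b)\dd x\lesssim\ell^\alpha\cB+J.
\end{equation}

\textit{Step 4: Estimate of $W_2$.}
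For $k\in A_\nu\setminus\{i,j\}$, let $r_k:=\min\{\ell,\min_{m\notin\{i,j,k\}}b_m\}$. This function does not depend on the coordinate $b_k$. Where $b+\delta_3\ge\rho/2$, we have $W_2(b)\lesssim W_1(b)$. At any other point of $G$, the three smallest of the numbers $b_m$ are $b_j,b_i,b_k$ for some $k$. Then $r_k=\rho$ and $b_k\le\delta_3$, so that
\[
W_2(b)\le\varphi_k:=r_k^{\alpha-1}\frac{b^2}{(b+b_k)^2}1_{\{b,b_k\le2r_k\}}.
\]
Consider
\[
X:=r_k^{\alpha-1}\frac{b\,b_k}{b+b_k}\,\zeta(b/r_k)\,\zeta(b_k/r_k),
\]
which vanishes unless $i\in A_\nu$. On its support, $b+\rho\lesssim r_k\le\ell$. Hence $X\lesssim v(b)$ and $\partial_kX\ge\varphi_k-CW_1(b)$. By~\eqref{eq:mono}, the estimate~\eqref{eq:W1} holds for $W_2$ as well.

\textit{Step 5: Conclusion.}
Outside $K$ we have $\rho=\ell$, and each $b_i$ is either zero or larger than $\eta_0$. This region contributes at most $C\ell^\alpha\cB$ to $\cW$. Altogether, $\cW\lesssim\ell^\alpha\cB+J$. By Young's inequality, \eqref{eq:v}, and~\eqref{eq:H1} with $\tau=\ell^\alpha$, we have for every $L\ge1$
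\[
J\lesssim\ell\cW+L\ell^\alpha\cT+L^{-1}(\ell^\alpha\cT+\cW).
\]
For $L$ large and $\ell$ small, the terms containing $\cW$ can be absorbed.
\end{proof}

\section{Approximate gradient-flow calibrations for regular clusters}\label{sec:calibration}

Let $\bar\chi$ be a strong solution satisfying~\eqref{eq:N}. The bounds~\eqref{eq:strong} remain true, with the same constant, if $\ell$ is decreased. From now on we take $\ell=\min\{\sqrt t,\ell_0\}$, or $\ell\equiv\ell_0$ in case~iii) of Theorem~\ref{thm:stab}. The number $\eta_0$ is that of $\hat f$. Two parameters $\ell_0\le\eta\le\eta_0/4$ will be chosen small, first $\eta$ and then $\ell_0$.

Proposition~\ref{prop:Hardy} holds for $f(\cdot,t)$, uniformly in $t$. Indeed, the change of variables $\Phi(\cdot,t)$ preserves the functions $b_i$, and it changes volumes, areas, and $\theta$ only by bounded factors. The same goes for~\eqref{eq:dist}.

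Let $D_t:=\partial_t+B\cdot\nabla$. We write
\[
u=O_*(m)\quad\text{if}\quad|u|+\ell^2|D_tu|\lesssim m .
\]
This notation is compatible with products. We have $D_tf=0$ and $D_tb_i=0$. Every function $u$ with $D_tu=0$ satisfies $D_t\nabla u=-(\nabla B)^{\mathsf T}\nabla u$. Thus~\eqref{eq:strong} gives $\nabla u=O_*(|\nabla u|)$ for such $u$, as well as
\begin{equation}\label{eq:Ostar}
\begin{gathered}
\nabla f=O_*(1),\qquad\nabla^2f=O_*(\rho^{\alpha-1}),\qquad\nabla^3f=O_*(\rho^{\alpha-2}),\\
B=O_*(\ell^{\alpha-1}),\qquad\nabla B=O_*(\ell^{\alpha-2}),\qquad|D_t\nabla f|\lesssim\ell^{\alpha-2}.
\end{gathered}
\end{equation}

By~\eqref{eq:Gamma}, the gradients $\nabla f_i$ are a calibration along the cluster up to a single scalar factor. We extend this factor by interpolation.

\begin{construction}[Approximate calibration]\label{con:xi}
Away from $\Sigma$, put
\[
\lambda_{kl}:=\frac{b_{kl}^{-3}}{\sum_{m<n}b_{mn}^{-3}},\qquad\Gamma:=\sum_{k<l}\lambda_{kl}\Gamma_{kl},
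\]
and put $\Gamma:=\Gamma_{ij}$ on $\Sigma_{ij}$. Let $\omega$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
\omega_i:=\omega(b_i/\eta),\qquad\pi_A:=\prod_{i\in A}\omega_i\prod_{i\notin A}(1-\omega_i).
\]
Then $\sum_A\pi_A=1$ and $\sum_{A\ni i,j}\pi_A=\omega_i\omega_j$. If $|A|\ge2$ and $\pi_A\ne0$ at some point, then $A$ is a junction by~\eqref{eq:dist}, and $\Gamma\gtrsim1$ at that point.

For a junction $A$, the points $(q^A_k)_{k\in A}$ from~\eqref{eq:N} are affinely independent by~\eqref{eq:Gamma}. Let $L^A(x,t)\colon\R^{|A|-1}\to\R^d$ be the linear map with $L^A(q^A_k-q^A_l)=\nabla f_{kl}$ for $k,l\in A$. We define
\[
\xi_i:=\Gamma^{-1/2}\sum_{A\text{ junction}}\pi_AL^Aq^A_i,\qquad
\xi_{ij}:=\frac{\xi_i-\xi_j}{\sigma_{ij}},\qquad g_i:=\Div\xi_i+B\cdot\xi_i ,
\]
and $\varepsilon_{ij}:=(\Gamma_{ij}/\Gamma)^{1/2}-1$ on $\{b_{ij}\le\eta_0\}$. \hfill$\diamondsuit$
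\end{construction}

\begin{proposition}\label{prop:xi}
For small $\eta$, the following holds for $t>0$.
\begin{itemize}
\item[i)] The fields $\xi_i$ and $D_t\xi_i$ are continuous and compactly supported, with $|\xi_i|\lesssim1$, $|D_t\xi_i|\lesssim\ell^{\alpha-2}$, and $\nabla\xi_i=O_*(\rho^{\alpha-1})$.
\item[ii)] On $\{b_{ij}\le\eta\}$ we have $\xi_{ij}=(1+\varepsilon_{ij})N_{ij}$, with $\varepsilon_{ij}=O_*(w(b_{ij}))$ and $|D_t\varepsilon_{ij}|\lesssim\ell^{\alpha-2}$. In particular, $\xi_{ij}=N_{ij}$ on $\Sigma_{ij}$.
\item[iii)] On the interface $I_{ij}$ of any partition,
\[
1-\xi_{ij}\cdot n\ge c\theta^2-C\min\{w(b_{ij}),\eta^\alpha\}.
\]
\item[iv)] Almost everywhere in $\bar\Omega_j$ we have $g_i-g_j=O_*(W(b_i))$.
\end{itemize}
The constants in \emph{iii)} do not depend on $\eta$, and no constant depends on $\ell_0$.
\end{proposition}

\begin{proof}
\textit{Step 1: Estimates for $\Gamma$.}
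Let $\{k,l\}\ne\{i,j\}$ and $R:=b_{ij}+b_{kl}$. At least three indices are involved, so $R\ge\max\{b_{ij},\delta_3\}$. We claim that
\[
\Gamma_{kl}-\Gamma_{ij}=O_*\big(R(R+\rho)^{\alpha-1}\big).
\]
This is trivial if $R>\eta_0$. Otherwise, by~\eqref{eq:dist}, there is a point of $\Sigma_{\{i,j,k,l\}}$ within distance $CR$. At that point $\Gamma_{kl}-\Gamma_{ij}$ and its material derivative vanish, by~\eqref{eq:Gamma}. The claim now follows from the bound on $\nabla^2f$ if $R\le c\rho$, and from the first line of~\eqref{eq:strong} if $R>c\rho$.

Since $\lambda_{kl}\lesssim(b_{ij}/R)^3$, we obtain
\begin{equation}\label{eq:G0}
\Gamma-\Gamma_{ij}=\sum_{\{k,l\}\ne\{i,j\}}\lambda_{kl}(\Gamma_{kl}-\Gamma_{ij})=O_*(w(b_{ij})).
\end{equation}
In particular, $\Gamma$ and $D_t\Gamma$ are continuous. Where $b_{ij}$ is the smallest of the numbers $b_{mn}$, we also have $|\nabla\lambda_{kl}|\lesssim\lambda_{kl}/b_{ij}\lesssim b_{ij}^2/R^3$. Hence, at such points,
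\begin{equation}\label{eq:G1}
\nabla(\Gamma-\Gamma_{ij})=O_*\Big(\rho^{\alpha-1}\frac{b_{ij}^2}{(b_{ij}+\delta_3)^2}\Big).
\end{equation}
It follows that $\nabla\Gamma=O_*(\rho^{\alpha-1})$ everywhere. Moreover, $|D_t\Gamma|\lesssim\ell^{\alpha-2}$ because $D_t\lambda_{kl}=0$. Together with~\eqref{eq:Ostar}, this proves i).

\textit{Step 2: Proof of ii) and iii).}
If $i,j\in A$, then $\Gamma^{-1/2}L^A(q^A_i-q^A_j)=\sigma_{ij}(1+\varepsilon_{ij})N_{ij}$. On $\{b_{ij}\le\eta\}$ only such sets $A$ have $\pi_A\ne0$. Thus ii) follows from Step~1.

Where $\pi_A\ne0$, the map $\Gamma^{-1/2}L^A$ changes each edge length of the non-degenerate simplex $(q^A_k)_{k\in A}$ by a factor $1+O(\eta^\alpha)$, by~\eqref{eq:G0} and~\eqref{eq:w}. Its norm is therefore at most $1+C\eta^\alpha$. For small $\eta$, the strict inequalities in~\eqref{eq:N} give
\[
|\xi_{ij}-\omega_i\omega_j(1+\varepsilon_{ij})N_{ij}|\le(1-c)(1-\omega_i\omega_j).
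\]
Consequently,
\[
1-\xi_{ij}\cdot n\ge\omega_i\omega_j\big(\tfrac12|n-N_{ij}|^2-|\varepsilon_{ij}|\big)+c(1-\omega_i\omega_j).
\]
Where $\omega_i\omega_j\neq0$, we have $b_{ij}\le4\eta\le\eta_0$ and $|\varepsilon_{ij}|\lesssim w(b_{ij})\lesssim\eta^\alpha$. This proves iii).

\textit{Step 3: Proof of iv).}
In $\bar\Omega_j$ we have $b_i=b_{ij}=:b$. By i) and~\eqref{eq:Ostar}, $g_i-g_j=O_*(\rho^{\alpha-1})$. This suffices where $b\ge c\min\{\rho,\delta_3\}$, because $\gamma(b)\gtrsim1$ there. At the remaining points, ii) and~\eqref{eq:G1} apply, and
\[
\frac{g_i-g_j}{\sigma_{ij}}=(1+\varepsilon_{ij})\kappa+N_{ij}\cdot\nabla\varepsilon_{ij},\qquad\kappa:=\Div N_{ij}+B\cdot N_{ij}.
\]
By~\eqref{eq:MCF}, $\kappa$ and $D_t\kappa$ vanish on $\Sigma_{ij}\setminus S$. By~\eqref{eq:Ostar}, $\nabla\kappa=O_*(\rho^{\alpha-2})$. The point is joined to $\Sigma_{ij}$ by a segment of length at most $Cb$, and $\rho$ is comparable along this segment if $c$ is small. So $\kappa=O_*(\rho^{\alpha-2}b)=O_*(W(b))$. Finally, \eqref{eq:G0}, \eqref{eq:G1}, and~\eqref{eq:w} give
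\[
\nabla\varepsilon_{ij}=O_*\big(W(b)+\rho^{\alpha-1}w(b)\big)=O_*(W(b)).\qedhere
\]
\end{proof}

\section{Stability of evolutions: Proof of Theorem~\ref{thm:stab}}

Let $\chi$ be a weak solution. We define
\[
\vartheta_i:=\ell^{\alpha/2-1}\frac{b_i}{b_i+\ell},\qquad h_i:=B\cdot\xi_i+\vartheta_i,\qquad h_{ij}:=\frac{h_i-h_j}{\sigma_{ij}},
\]
and the relative energy
\begin{equation}\label{eq:relen}
\cE(t):=\Lambda(t)-E[\bar\chi(t)]+\sum_i\int(\chi_i-\bar\chi_i)h_i\dd x .
\end{equation}
Apart from the bulk weights $\vartheta_i$, the functional of~\cite{FHLS} corresponds to the choice $h_i=-\Div\xi_i$. The advantage of $B\cdot\xi_i$ is that the singular quantity $\Div\xi_i$ never has to be integrated over the interfaces of $\chi$.

\textit{Step 1: Coercivity.}
By the Gauss--Green formula, $\sum_i\int\chi_i\Div\xi_i\dd x=\int\xi_{ij}\cdot n\dd\mu^\chi$. For $\bar\chi$, this expression equals $E[\bar\chi]$. Hence
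\[
\cE=\big(\Lambda-E[\chi]\big)+\int(1-\xi_{ij}\cdot n)\dd\mu^\chi+\sum_{i\ne j}\int_{\Omega_i\cap\bar\Omega_j}(g_i-g_j)\dd x+\ell^{\alpha/2}\cB .
\]
By Propositions~\ref{prop:xi} and~\ref{prop:Hardy}, the sum of the two middle terms is at least
\[
c\cT-C\eta^\alpha\cT-C(\eta)\ell^\alpha(\cT+\cB).
\]
It is at most $C(\eta)(\cT+\ell^\alpha\cB)$, because $1-\xi_{ij}\cdot n\lesssim\theta^2+\min\{w(b_{ij}),1\}$. We fix first $\eta$ and then $\ell_0$ small enough, and obtain
\begin{equation}\label{eq:coercive}
\cE\approx\cD .
\end{equation}

\textit{Step 2: The relative energy inequality.}
For $t>0$ the functions $h_i$ are continuous and have locally integrable first derivatives. Outside a ball they are constant in space, and $h_P$ vanishes there. By approximation they are admissible in~\eqref{eq:transport}, so $\cE$ is locally absolutely continuous on $(0,T]$. Put
\[
m_i:=D_th_i+h_i\Div B=\partial_th_i+\Div(h_iB).
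\]
Then, for a.e.\ $t$,
\[
\frac{\mathrm d}{\mathrm dt}\sum_i\int\chi_ih_i\dd x=\int h_{ij}(V_{ij}-B\cdot n)\dd\mu^\chi+\sum_i\int\chi_im_i\dd x.
\]
Define
\[
F[\chi]:=\int(\Div B-n\cdot\nabla B\,n)\dd\mu^\chi+\sum_i\int\chi_im_i\dd x.
\]
Since $\bar\chi$ is transported by $B$, the derivative of $E[\bar\chi]+\sum_i\int\bar\chi_ih_i\dd x$ is $F[\bar\chi]$.

We differentiate~\eqref{eq:relen} and add zero in the form of~\eqref{eq:firstvar} with $X=B$. On the interfaces, $H$ is parallel to $n$, and completing two squares yields
\[
-\tfrac12V_{ij}^2+h_{ij}(V_{ij}-B\cdot n)-\tfrac12|H|^2+H\cdot B\le\tfrac12(h_{ij}-B\cdot n)^2 .
\]
On the excess varifold, whose mass is at most $\Lambda-E[\chi]$, we use
\[
-\tfrac12|H|^2+H\cdot B+\Div^{\mathrm{tan}}B\le C(|B|^2+|\nabla B|)\lesssim\ell^{\alpha-2}.
\]
The result is
\begin{equation}\label{eq:REI}
\cE'\le\frac12\int(h_{ij}-B\cdot n)^2\dd\mu^\chi+F[\chi]-F[\bar\chi]+C\ell^{\alpha-2}\big(\Lambda-E[\chi]\big).
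\end{equation}

\textit{Step 3: Estimate of the right-hand side.}
We will bound all surface integrands by a multiple of
\[
\mathcal R:=\ell^{-2}\big(\ell^\alpha\theta^2+\min\{w(b_{ij}),\ell^\alpha\}\big).
\]
By Proposition~\ref{prop:Hardy}, $\int\mathcal R\dd\mu^\chi\lesssim\ell^{\alpha-2}(\cT+\cB)$. By~\eqref{eq:w}, $\mathcal R\gtrsim\ell^{\alpha-2}$ where $b_{ij}>\eta$.

First, $h_{ij}-B\cdot n=B\cdot(\xi_{ij}-n)+(\vartheta_i-\vartheta_j)/\sigma_{ij}$. We have $|B|^2\lesssim\ell^{2\alpha-2}$ and $|\xi_{ij}-n|^2\lesssim\theta^2+\min\{w(b_{ij}),1\}$. Also $\vartheta_i^2+\vartheta_j^2\lesssim\mathcal R$ by~\eqref{eq:w}. Hence $(h_{ij}-B\cdot n)^2\lesssim\mathcal R$.

Next, put $\zeta_i:=D_t\xi_i+\xi_i\Div B-\nabla B\,\xi_i$. This field is continuous, and
\[
\Div\zeta_i=(D_t+\Div B)\Div\xi_i\in L^1 .
\]
The identity follows by differentiating in time the Piola identity
\[
\Div\big(\det\nabla\Phi\,(\nabla\Phi)^{-1}\xi_i\circ\Phi\big)=\det\nabla\Phi\,(\Div\xi_i)\circ\Phi .
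\]
Since $h_i=g_i+\vartheta_i-\Div\xi_i$, the Gauss--Green formula gives
\begin{gather*}
F[\chi]=\int K_{ij}\dd\mu^\chi+\sum_i\int\chi_i(D_t+\Div B)(g_i+\vartheta_i)\dd x,\\
K_{ij}:=(1-\xi_{ij}\cdot n)\Div B-n\cdot\nabla B\,(n-\xi_{ij})-n\cdot D_t\xi_{ij}.
\end{gather*}
Where $b_{ij}>\eta$, we have $|K_{ij}|\lesssim\ell^{\alpha-2}\lesssim\mathcal R$. Where $b_{ij}\le\eta$, write $N=N_{ij}$. From $D_tf_{ij}=0$ we get $D_tN=-(\nabla B)^{\mathsf T}N+(N\cdot\nabla B\,N)N$. Therefore
\begin{align*}
K_{ij}={}&(\Div B+N\cdot\nabla B\,N)(1-N\cdot n)-(n-N)\cdot\nabla B\,(n-N)\\
&+O\big(|\nabla B||\varepsilon_{ij}|+|D_t\varepsilon_{ij}|\big).
\end{align*}
By Proposition~\ref{prop:xi}~ii), we again have $|K_{ij}|\lesssim\mathcal R$. In particular, $K_{ij}=0$ when $\chi=\bar\chi$.

In $F[\chi]-F[\bar\chi]$, the terms containing $g$ add up to
\[
\sum_{i\ne j}\int_{\Omega_i\cap\bar\Omega_j}(D_t+\Div B)(g_i-g_j)\dd x\le C\ell^{-2}\cW,
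\]
by Proposition~\ref{prop:xi}~iv). The terms containing $\vartheta$ are at most $C\ell^{\alpha-2}\cB$. Indeed, $\vartheta_i$ vanishes on $\bar\Omega_i$, and $D_t\vartheta_i\le0$ because $\ell$ is non-decreasing. Collecting these bounds in~\eqref{eq:REI} and using~\eqref{eq:H2} and~\eqref{eq:coercive}, we arrive at
\[
\cE'\le C\ell^{\alpha-2}\big(\Lambda-E[\chi]+\cT+\cB\big)\le C\ell^{\alpha/2-2}\cE .
\]
The function $\ell^{\alpha/2-2}$ is integrable on $(0,T)$, so Gronwall's inequality proves i). In case iii), the construction and its estimates extend by continuity to $t=0$, and the same argument applies on $[0,T]$.

\textit{Step 4: The initial layer.}
Let $\epsilon\le1$ and $\Delta:=\|\chi(0)-\bar\chi(0)\|_{L^1}$. Then $E_0\lesssim1$. By~\eqref{eq:transport}, \eqref{eq:Lambda}, the Cauchy--Schwarz inequality, and the bound on $B$,
\begin{equation}\label{eq:trivial}
\|\chi(s)-\bar\chi(s)\|_{L^1}\lesssim\Delta+\sqrt s .
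\end{equation}
Moreover, $|h_i|\lesssim\ell^{\alpha/2-1}$ and $|\frac{\mathrm d}{\mathrm dt}E[\bar\chi]|\lesssim\ell^{\alpha-2}$. So for $s\le\ell_0^2$, the definition~\eqref{eq:relen} gives
\[
\cE(s)\lesssim(E_0-E[\bar\chi(0)])_++s^{\alpha/4}+s^{\alpha/4-1/2}\Delta .
\]
If $\epsilon=0$, we let $s\to0$ and conclude from i) that $\cD\equiv0$. If $0<\Delta\le\ell_0$, we choose $s=\Delta^2$; if $\Delta=0$, we again let $s\to0$. In both cases $\cD(t)\lesssim\epsilon$ for $t>\Delta^2$.

For $0<r\le\eta_0$, the set $\{0<b_i\le r\}$ has volume at most $Cr$. Therefore
\[
\|\chi-\bar\chi\|_{L^1}=2\sum_i|\Omega_i\setminus\bar\Omega_i|\lesssim r+\ell\cB/r\le r+\cD/r .
\]
Taking $r=\eta_0\sqrt\epsilon$, or $r\to0$ if $\epsilon=0$, proves ii) for these times. If $t\le\Delta^2$ or $\Delta>\ell_0$, then~\eqref{eq:trivial} suffices. \qed

\section{The linearized flow on a model cone}\label{sec:linear}

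Fix affinely independent points $(q_i)_{i\in A}$ in $\R^d$ with $|q_i-q_j|=\sigma_{ij}$, where $|A|=k+1\ge2$. In this section $\Sigma=\Sigma^A$ is the \emph{model cone} of the functions $f_i(x)=q_i\cdot x$, $i\in A$. Its sheets are convex cones with constant normals $e_{ij}=(q_i-q_j)/\sigma_{ij}$. We denote the $k$-dimensional span of these normals by $V$. The cone is invariant under translations in $V^\perp$.

A \emph{normal field} is a family of functions $u_{ij}=-u_{ji}$ on the sheets $\Sigma_{ij}$ with
\begin{equation}\label{eq:cocycle}
\sigma_{ij}u_{ij}+\sigma_{jl}u_{jl}+\sigma_{li}u_{li}=0\quad\text{on each }\Sigma_{ijl}.
\end{equation}
Every vector field $U$ induces the normal field $e\cdot U:=(e_{ij}\cdot U)$. We write $\cP$ for the space of normal fields induced by the infinitesimal rigid motions $x\mapsto a+Kx$, with $K$ skew-symmetric.

\subsection{Weighted H\"older spaces}
Let $T\le1$ and $\rho=\min\{\delta_4,\sqrt t\}$. Fix $c_0>0$ so small that $\rho$ varies at most by a factor $2$ on each cylinder $Q_{4c_0\rho(z)}(z)$, and that at most three phases meet this cylinder. Consider a function $u$ on $\R^d\times[0,T]$, or on a sheet times $[0,T]$. For $z=(x,t)$ with $\rho=\rho(z)>0$, let $|u|_{m+\alpha;z}$ be the $C^{m+\alpha}$ norm of $u(x+\rho\,\cdot,t+\rho^2\,\cdot)$ on the part of $Q_{c_0}(0)$ where this function is defined. Put
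\begin{align*}
\|u\|'_{-1}&:=\sup_z\rho^{1-\alpha}|u|_{1+\alpha;z},\\
\|u\|'_m&:=\|u\|_{C^{m+\alpha}}+\sup_z\rho^{-m-\alpha}|u-T^m_zu|_{m+2+\alpha;z},\qquad m=0,1,
\end{align*}
where $T_z^mu$ is the spatial Taylor polynomial of degree $m$ at $z$. With $D:=t\partial_t$, let $Z^m$ be the Banach space with norm $\|u\|_m:=\sum_{a=0}^2\|D^au\|'_m$.

For $m=0,1$, let $Z^m_0$ be the subspace of functions vanishing at $t=0$, and put $Z_0^{-1}:=Z^{-1}$. Elements of these spaces are extended by zero to $t<0$. If $u\in Z^0$, then $Du$ and $D^2u$ vanish at $t=0$, since otherwise $u$ or $Du$ would diverge logarithmically. The same definitions apply to the sheets of a smooth transversal map.

The following facts are consequences of the product and chain rules and of $\rho\le\sqrt T$. All bounds are uniform in $T$.
\begin{itemize}
\item[(Z1)] The maps $\nabla\colon Z^1\to Z^0$, $\nabla\colon Z^0\to Z^{-1}$, and $\partial_t\colon Z^1\to Z^{-1}$ are bounded, and so is restriction to a sheet.
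\item[(Z2)] For $m=-1,0$ and $u\in Z^m_0$, we have $\|au\|_m\lesssim(\sup|a|+T^{\alpha/2}\|a\|_0)\|u\|_m$.
\item[(Z3)] The embeddings $Z^1_0\subset Z_0^0$ and $Z^0\subset Z^{-1}$ have norm at most $CT^{(1-\alpha)/2}$.
\item[(Z4)] $Z^0$ is a Banach algebra, and composition with a smooth function is a smooth map on it, with derivatives bounded on bounded sets.
\end{itemize}

Let $Y$ be the space of pairs $(F,g)$ of families $F_{ij}=-F_{ji}\in Z^{-1}$ and $g_{ij}=g_{ji}\in Z^0_0$ on the sheets. Let $X$ be the space of pairs $(U,p)$, where $U\in Z^1_0$ is a vector field on $\R^d$ and $p_{ij}=p_{ji}\in Z^0_0$ is a family with $p_{ij}=p_{jl}$ on each $\Sigma_{ijl}$.

\begin{proposition}\label{prop:linear}
Let $\alpha<\alpha_0$, with $\alpha_0$ from Lemma~\ref{lem:Liouville}. The operator $\mathcal L^A\colon X\to Y$,
\[
\mathcal L^A(U,p):=\big(e_{ij}\cdot(\partial_t-\Delta_{\Sigma_{ij}})U,\ e_{ij}\cdot\nabla U\,e_{ij}-p_{ij}\big),
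\]
has a linear right inverse which is bounded uniformly in $T\le1$.
\end{proposition}

The second component linearizes~\eqref{eq:Gamma} rather than~\eqref{eq:Herring}. This matters because the conditions~\eqref{eq:Herring} on different triple junctions are not independent where four phases meet. In the form~\eqref{eq:Gamma}, the data need no compatibility condition there.

We first rewrite the problem in terms of $u=e\cdot U$. On $\Sigma_{ijl}$, let $\tau_{ab}$ be the inner conormal of $\Sigma_{ab}$, for $ab\in\{ij,jl,li\}$. Then $\tau_{ab}=Re_{ab}$, where $R$ is a rotation by a right angle in the plane spanned by the three normals. Let $M$ be the symmetric map of this plane with $e_{ab}\cdot Me_{ab}=g_{ab}$.

For a linear map $K$ of this plane, the three numbers $e_{ab}\cdot Ke_{ab}$ agree if and only if $K\in\operatorname{span}\{\mathrm{Id},R\}$. This in turn holds if and only if the three numbers $e_{ab}\cdot KRe_{ab}$ agree. We apply this to the planar part of $\nabla U-M$. It shows that $\mathcal L^A(U,p)=(F,g)$ for some $p$ if and only if
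\begin{equation}\label{eq:lin}
\begin{gathered}
(\partial_t-\Delta)u_{ij}=F_{ij}\quad\text{on }\Sigma_{ij},\\
\partial_{\tau_{ab}}u_{ab}-e_{ab}\cdot M\tau_{ab}\ \text{ is the same for all }ab\in\{ij,jl,li\}\text{ on }\Sigma_{ijl}.
\end{gathered}
\end{equation}
The weak form of~\eqref{eq:lin} is that, for all compactly supported $H^1$ normal fields $\phi$,
\begin{equation}\label{eq:weaklin}
\begin{aligned}
&\sum_{i<j}\sigma_{ij}\int_{\Sigma_{ij}}\big(\partial_tu_{ij}\,\phi_{ij}+\nabla u_{ij}\cdot\nabla\phi_{ij}-F_{ij}\phi_{ij}\big)\\
&\qquad=-\sum_{i<j<l}\int_{\Sigma_{ijl}}\sum_{ab}\sigma_{ab}(e_{ab}\cdot M\tau_{ab})\phi_{ab}.
\end{aligned}
\end{equation}
Thus Proposition~\ref{prop:linear} follows from Lemmas~\ref{lem:Schauder} and~\ref{lem:ext} below.

\subsection{A Liouville theorem}
Write $\|u\|_{z,r}^2:=r^{-d-1}\int_{Q_r(z)\cap(\Sigma\times\R)}|u|^2$. For the tetrahedral cone, the stationary part of the next lemma is closely related to the analysis of Jacobi fields by Colombo, Edelen, and Spolaor~\cite{CES}.

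\begin{lemma}\label{lem:Liouville}
There is $\alpha_0=\alpha_0(\sigma)\in(0,1]$ with the following property for all $\alpha<\alpha_0$ and all model cones. If a normal field $u$ solves~\eqref{eq:weaklin} with $F=0$ and $g=0$ on $\Sigma\times(-\infty,0]$, and $\|u\|_{0,R}\lesssim R^{1+\alpha}$ for large $R$, then $u\in\cP$. Conversely, all elements of $\cP$ are solutions.
\end{lemma}

\begin{proof}
The converse is clear from the equivalence above, since $e\cdot Ke=0$ for skew-symmetric $K$.

\textit{Step 1: Stationary solutions on $\Sigma\cap V$.}
We claim that a stationary $H^1_{\mathrm{loc}}$ solution on $\Sigma\cap V$ with root mean square $O(R^{1+\alpha})$ on $B_R$ is induced by an infinitesimal rigid motion of $V$. For $k=1$ this is trivial. For $k=2$, the solution is affine on each of the three rays, with a common slope and subject to~\eqref{eq:cocycle}, so the claim holds.

Let $k\ge3$. The link of each sheet is a convex spherical simplex of dimension $N=k-2$ and diameter less than $\pi$. Its first nonzero Neumann eigenvalue $\mu_1$ is larger than $N$. For $N=1$ this is elementary. For $N\ge2$ it follows from~\cite[Theorem~1.3]{CMS}: on every essentially non-branching $\mathrm{CD}(N-1,N)$ space, in particular on a convex domain of $\mathbb S^N$, one has $\mu_1\ge N$ and $\pi-\operatorname{diam}\le C(N)(\mu_1-N)^{1/N}$.

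Let $\mu_A>k-2$ be the smallest of these eigenvalues over all sheets. Define $\gamma_A>1$ by $\gamma_A(\gamma_A+k-3)=\mu_A$. We let $\alpha_0$ be the minimum of $1$ and of the numbers $\gamma_A-1$, over all $A$ with $|A|\ge4$ for which a model cone exists.

Consider the quadratic form $\sum_{i<j}\sigma_{ij}\int|\nabla\phi_{ij}|^2$ on the links, relative to $\sum_{i<j}\sigma_{ij}\int\phi_{ij}^2$. Without the constraint~\eqref{eq:cocycle}, it has exactly $k(k+1)/2$ eigenvalues below $\mu_A$, one for each sheet. By the min-max principle, it has at most that many under the constraint.

On the other hand, translations of $V$ give constrained eigenfunctions with eigenvalue $0$, and rotations give eigenfunctions with eigenvalue $k-2$. They span a space of dimension $k+k(k-1)/2=k(k+1)/2$. Indeed, the $e_{ij}$ span $V$; and if $K$ is skew-symmetric and $e_{ij}\cdot Kx=0$ on $\Sigma_{ij}\cap V$, then $Ke_{ij}$ is parallel to $e_{ij}$, hence zero. So there are no other eigenfunctions with eigenvalue below $\mu_A$.

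Now expand the solution in constrained eigenfunctions. For the eigenvalue $\gamma(\gamma+k-3)$, $\gamma\ge0$, the coefficient solves an Euler equation in $r$. It is a multiple of $r^\gamma$, because the second solution, $r^{3-k-\gamma}$ or $\log r$, has infinite energy near the origin. The growth bound forces $\gamma\le1+\alpha<\gamma_A$. This proves the claim.

\textit{Step 2: The general case.}
Write $x=(x',y)\in V\oplus V^\perp$. The problem is invariant under translations in $t$ and $y$, and cutoff functions preserve~\eqref{eq:cocycle}. The Caccioppoli inequalities therefore give
\[
\|\partial_t^a\partial_y^\beta u\|_{0,R}\lesssim R^{1+\alpha-2a-|\beta|}.
\]
Letting $R\to\infty$, we see that all derivatives of sufficiently high order vanish. So $u$ is a polynomial in $(t,y)$.

A nonzero coefficient with maximal $2a+|\beta|$ is a stationary solution on $\Sigma\cap V$ of growth $R^{1+\alpha-2a-|\beta|}$. By Step~1 it cannot decay, so $2a+|\beta|\le1$. Hence, again by Step~1,
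\[
u=e\cdot(a_0+Kx'+Ly),
\]
where $a_0\in V$, $K$ is skew-symmetric on $V$, and $L\colon V^\perp\to V$ is linear. Since $e\cdot L^{\mathsf T}x'=0$, this field belongs to $\cP$.
\end{proof}

\subsection{Schauder estimates}

\begin{lemma}\label{lem:Schauder}
For $\alpha<\alpha_0$ and $(F,g)\in Y$, problem~\eqref{eq:lin} has a solution $u$ which is a normal field of class $Z^1_0$ on each sheet. It depends linearly on the data, and $\|u\|_1\lesssim\|(F,g)\|_Y$.
\end{lemma}

\begin{proof}
In Steps 1--3 we only use that $\|F\|'_{-1}+\|g\|'_0\le1$ and $g(\cdot,0)=0$.

\textit{Step 1: Weak solutions.}
Extend each $g_{ij}$ to a $C^\alpha$ function on $\R^d\times(-\infty,T]$. Let $M(z)$ be the symmetric map of $V$, extended by zero, with $e_{ij}\cdot M(z)e_{ij}=g_{ij}(z)$ for all pairs. It exists because the tensors $e_{ij}\otimes e_{ij}$, $i<j$, form a basis of the symmetric tensors on $V$. The field $M$ is bounded in $C^\alpha$, and it produces the boundary terms of~\eqref{eq:weaklin}.

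The set $S$ has codimension at least two in each sheet. Hence the bound $|F|\le\rho^{\alpha-1}$ gives
\begin{equation}\label{eq:Morrey}
\|F\|_{z,r}\lesssim r^{\alpha-1}\quad\text{for all $z$ and all }r>0.
\end{equation}
The Galerkin method, in the energy space with weight $e^{-|x-x_0|}$, gives a unique weak solution with zero initial data. The energy estimate is uniform in $x_0$, so $\sup_z\|u\|_{z,1}\lesssim1$.

\textit{Step 2: The $C^{1+\alpha}$ estimate.}
We use the blow-up method of Simon~\cite{Simon}, with the choice of scales as in~\cite{Serra}. For $z=(x,t)\in\Sigma\times(-\infty,T]$, let $u^z:=u-e\cdot M(z)(\cdot-x)$. This field solves~\eqref{eq:weaklin} with $M-M(z)$ in place of $M$. Put
\[
\operatorname{Exc}(z,r):=r^{-1-\alpha}\inf_{p\in\cP}\|u^z-p\|_{z,r}.
\]
By Step~1, its supremum over all $z$ and all $r\ge r_0$ is finite for each $r_0>0$. We claim that $\operatorname{Exc}\lesssim1$. If not, there are solutions $u_n$, points $z_n=(x_n,t_n)$, and radii $r_n$ with
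\[
\Theta_n:=\operatorname{Exc}_n(z_n,r_n)\to\infty,\qquad\operatorname{Exc}_n(z_n,r)\le2\Theta_n\quad\text{for }r\ge r_n .
\]

Along a subsequence, each $b_i(x_n)/r_n$ converges in $[0,\infty]$. Let $A'$ be the set of indices with finite limit; then $|A'|\ge2$. There are $R_0\ge1$ and $x_n'\in\Sigma_{A'}$ with $|x_n'-x_n|\le R_0r_n/2$. On each fixed ball, $(\Sigma-x'_n)/r_n$ coincides with the model cone $\Sigma^{A'}$ for large $n$.

Let $p_{n,m}\in\cP$ be optimal at the radius $2^mR_0r_n$, and set
\[
v_n:=\frac{(u_n^{z_n}-p_{n,0})(x_n'+r_n\,\cdot,\,t_n+r_n^2\,\cdot)}{\Theta_nr_n^{1+\alpha}}.
\]
After the same rescaling, $p_{n,m+1}-p_{n,m}$ has size $O(2^{m(1+\alpha)})$ on $\Sigma^{A'}\cap B_{2^{m-1}R_0}$. It is affine on each sheet, so it has size $O(2^{m\alpha}R)$ on every larger ball $B_R$. Summing over $m$ gives $\limsup_n\|v_n\|_{0,R}\le C(R_0)R^{1+\alpha}$ for $R\ge R_0$.

By~\eqref{eq:Morrey} and the H\"older bound for $M$, the data of $v_n$ tend to zero locally. By the local energy estimate and the Aubin--Lions lemma, a subsequence of $v_n$ converges in $L^2$, on every $Q_R(0)$, to a solution with zero data. This limit lies in $\cP$ by Lemma~\ref{lem:Liouville}. Therefore $\operatorname{Exc}_n(z_n,r_n)=o(\Theta_n)$, a contradiction.

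We have shown that $u$ is approximated on each sheet, at every point and every scale $r$, by time-independent affine functions with error $O(r^{1+\alpha})$. Campanato's characterization of H\"older spaces yields $\|u\|_{C^{1+\alpha}}\lesssim1$.

\textit{Step 3: The weighted estimate.}
Let $\rho=\rho(z)>0$, and choose $p\in\cP$ such that $v:=u^z-p$ satisfies $\|v\|_{z,4c_0\rho}\lesssim\rho^{1+\alpha}$. In $Q_{4c_0\rho}(z)$, the cone is a hyperplane or a part of three half-hyperplanes with a common boundary. In the second case, identify the half-hyperplanes with each other. Then $\sigma_{ij}v_{ij}+\sigma_{jl}v_{jl}+\sigma_{li}v_{li}$ solves a heat equation with zero Dirichlet data. The differences $v_{ij}-v_{jl}$ and $v_{jl}-v_{li}$ solve heat equations with Neumann data linear in $g-g(z)$.

After rescaling to unit size, the right-hand sides are $O(\rho^{1+\alpha})$ in $C^{1+\alpha}$, and the Neumann data are $O(\rho^{1+\alpha})$ in $C^{2+\alpha}$. The classical interior and boundary Schauder estimates~\cite[Chapter~IV]{LSU} give $|v|_{3+\alpha;z}\lesssim\rho^{1+\alpha}$. Thus $\|u\|'_1\lesssim1$.

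\textit{Step 4: Time derivatives.}
We use time rescaling, as in Angenent's parameter trick~\cite{Angenent}. For $\lambda\in(\frac12,1)$ let $u_\lambda(x,t):=u(x,\lambda t)$. The quotient $(u_\lambda-u)/(\lambda-1)$ solves the problem with data
\[
\Big(\frac{F_\lambda-F}{\lambda-1}+(\partial_tu)_\lambda,\ \frac{g_\lambda-g}{\lambda-1}\Big).
\]
These data are bounded in the primed norms by $C\|(F,g)\|_Y$. Letting $\lambda\to1$, we find that $\|Du\|_1'\lesssim\|(F,g)\|_Y$ and that $Du$ solves the problem with data $(DF+\partial_tu,Dg)$. Since $D\partial_tu=\partial_tDu-\partial_tu$, the argument can be repeated to estimate $D^2u$.
\end{proof}

\subsection{Extension of normal fields}

\begin{lemma}\label{lem:ext}
There is a linear map $u\mapsto U$, from normal fields of class $Z^1_0$ to vector fields of class $Z^1_0$ on $\R^d$, with $e\cdot U=u$ and $\|U\|_1\lesssim\|u\|_1$.
\end{lemma}

\begin{proof}
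\textit{Step 1: An extension without weights.}
Let $A=\{0,\dots,k\}$. We construct functions $U_j$ on $\R^d$ with $U_i-U_j=\sigma_{ij}u_{ij}$ on $\Sigma_{ij}$, starting from $U_0=0$. Suppose that $U_0,\dots,U_{j-1}$ are known.

The closure of phase $j$ is the orthant $\{y_i:=f_{ij}\ge0,\ i\ne j\}$. On its facets $\Sigma_{ij}$, $i<j$, the function $U_j$ must equal $v:=U_i-\sigma_{ij}u_{ij}$. These prescriptions agree on intersections, by~\eqref{eq:cocycle}. Let $\Pi_I$ be the projection which sets $y_i=0$ for $i\in I$. On the orthant, put
\[
U_j:=\sum_{\emptyset\ne I\subset\{0,\dots,j-1\}}(-1)^{|I|+1}v\circ\Pi_I .
\]
On each of the facets in question, the terms cancel in pairs and leave $v$. Extend $U_j$ to $\R^d$ by higher-order reflection in each $y_i$, matching derivatives up to order three.

Let $E^Au$ be the $V$-valued field with $(q_j-q_0)\cdot E^Au=U_j$. Then $e\cdot E^Au=u$. The operator $E^A$ is built from finitely many compositions with linear maps of space. So it commutes with $D$, and it is bounded for each of the seminorms which make up the norms of $C^{1+\alpha}$ and $C^{3+\alpha}$, on any time interval.

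\textit{Step 2: Restoring the weights.}
Take a Whitney partition of unity $(\phi_\nu)$ of $\R^d\setminus S$, and cutoffs $\tilde\phi_\nu$ equal to $1$ on $\operatorname{supp}\phi_\nu$. They are supported in balls $B_\nu$ of bounded overlap and of radius $r_\nu\approx\min\{\delta_4,1\}$. We choose the balls so small that on $B_\nu$ the cone coincides with $\Sigma^{A_\nu}$ for some $A_\nu$ with $|A_\nu|\le3$.

Let $U^0:=E^Au$ and $P_\nu:=U^0*K_{r_\nu}$. Here $K_r$ is the parabolic rescaling of a smooth kernel $K(y,s)$ of mass one, which is even in $y$ and compactly supported in $\{s>0\}$. Put $U:=U^0$ on $S$, and elsewhere
\[
U:=\sum_\nu\Big(\phi_\nu P_\nu+\tilde\phi_\nu E^{A_\nu}\big(\phi_\nu(u-e\cdot P_\nu)\big)\Big).
\]
Then $e\cdot U=u$, and $U$ vanishes at $t=0$.

Normalize $\|u\|_1\le1$. The function $U^0-P_\nu$ is $O(r_\nu^{1+\alpha})$, its gradient is $O(r_\nu^\alpha)$, and its $C^{1+\alpha}$ seminorm is $O(1)$. The same bounds then hold for $\phi_\nu(u-e\cdot P_\nu)=\phi_\nu e\cdot(U^0-P_\nu)$, and by Step~1 for each summand of $U-U^0$. By bounded overlap, $\|U\|_{C^{1+\alpha}}\lesssim1$.

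On $B_\nu$ we have $\rho\approx\min\{r_\nu,\sqrt t\}$, which does not depend on $x$. For $m\in\{2,3,3+\alpha\}$, the local seminorms of parabolic order $m$ of $u$ and of $P_\nu$ are $O(\rho^{1+\alpha-m})$ there. By the bounds of the previous paragraph, this property survives multiplication of $u-e\cdot P_\nu$ by $\phi_\nu$, the application of $E^{A_\nu}$, and multiplication by $\tilde\phi_\nu$. It also holds for $\sum_{\nu'}\phi_{\nu'}P_{\nu'}=P_\nu+\sum_{\nu'}\phi_{\nu'}(P_{\nu'}-P_\nu)$. Hence $\|U\|'_1\lesssim1$.

Finally, $DP_\nu=(DU^0)*K_{r_\nu}+U^0*(\partial_s(sK))_{r_\nu}$. The kernel $\partial_s(sK)$ annihilates time-independent functions, so the last term is $O(r_\nu^{1+\alpha})$ together with all its derivatives at scale $r_\nu$. It therefore obeys all the bounds used above. The same estimates thus apply to $DU$ and, after one more differentiation, to $D^2U$.
\end{proof}

\section{Existence of strong solutions: Proof of Theorem~\ref{thm:ex}}

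\textit{Step 1: A smooth reference cluster.}
Let $f^0\in C^{1,\alpha}$ define the initial cluster. Choose $C^{1,\alpha}$ charts $O_1,\dots,O_m$ for $f^0$ and cutoffs $\psi_\nu$ as in Section~\ref{sec:Hardy}, and put $\psi_0:=1-\sum_{\nu\geq1}\psi_\nu$. Let $\hat f$ be a mollification of $f^0$ which is sufficiently close to $f^0$ in $C^1$. Set
\[
f^{(\nu)}:=f^0+(\psi_0+\dots+\psi_\nu)(\hat f-f^0).
\]
All these maps are transversal, $f^{(0)}$ has the same partition as $f^0$, and $f^{(m)}=\hat f$.

On $O_\nu$, the maps $f^{(\nu-1)}$ and $f^{(\nu)}$ give two coordinate systems which are $C^1$-close and agree outside $\operatorname{supp}\psi_\nu$. Their transition map, extended by the identity, is a $C^{1,\alpha}$ diffeomorphism of $\R^d$ which maps one partition to the other. By composition we obtain a $C^{1,\alpha}$ diffeomorphism $\Phi_0$, equal to the identity outside a ball, which maps the partition of $\hat f$ to the initial cluster. In Steps 2--4, the sheets and the spaces $X,Y$ are those of $\hat f$.

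\textit{Step 2: The nonlinear problem.}
For a map $\Phi$ with invertible gradient, define on $\Sigma_{ij}$
\[
\nu_{ij}:=(\nabla\Phi)^{-\mathsf T}\nabla\hat f_{ij},\quad N:=\frac{\nu_{ij}}{|\nu_{ij}|},\quad
G:=(\nabla\Phi)^{-1}(\mathrm{Id}-N\otimes N)(\nabla\Phi)^{-\mathsf T}.
\]
Differentiating $f\circ\Phi=\hat f$ twice shows that the left-hand side of~\eqref{eq:MCF}, composed with $\Phi$, equals
\[
\cN^1_{ij}:=N\cdot(\partial_t\Phi-G:\nabla^2\Phi)+|\nu_{ij}|^{-1}G:\nabla^2\hat f_{ij}.
\]

Let $\Phi_*(\cdot,t)$ be the mollification of $\Phi_0$ at scale $\sqrt t$, with an even, compactly supported kernel. Then $\|\Phi_*-\mathrm{id}\|_1\lesssim1$. By~\eqref{eq:Gamma} and~\eqref{eq:dist}, the functions $-\log(|\nu_{ij}|/\sigma_{ij})$ computed from $\Phi_0$ form a single $C^\alpha$ function on $\Sigma$. Extend it to $\R^d$ and mollify it in the same way, to get $p_*\in Z^0$. For $(U,p)\in X$ and $\Phi:=\Phi_*+U$, set
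\[
\cN(U,p):=\big(\cN^1_{ij},\ -\log(|\nu_{ij}|/\sigma_{ij})-p_*-p_{ij}\big).
\]

Fix a ball in $X$. On this ball, $|\nabla\Phi-\nabla\Phi_0|=O(T^{\alpha/2})$. By (Z1)--(Z4), $\cN$ is therefore a smooth map from the ball to $Y$ if $T$ is small, and $\|\cN(0)\|_Y\le C_1$ with $C_1$ independent of $T$. Its derivative is
\begin{equation}\label{eq:DN}
\mathrm d\cN(U,p)[U',p']=\big(N\cdot(\partial_tU'-G:\nabla^2U'),\ N\cdot\nabla U'(\nabla\Phi)^{-1}N-p'_{ij}\big)+\mathcal S[U'].
\end{equation}
Here $\mathcal S[U']$ has only a first component. It is a sum of products of $\nabla U'$, a smooth function of $(x,\nabla\Phi)$, and one of $1$, $\partial_t\Phi$, $\nabla^2\Phi$. Since $\nabla U'$ vanishes at $t=0$, (Z2) shows that $\mathcal S$ has norm $O(T^{\alpha/2})$.

\textit{Step 3: An approximate right inverse.}
We freeze coefficients, as in~\cite[Chapter~IV]{LSU}. Let $x_0\in\Sigma$, and let $A$ be the set of phases meeting at $x_0$. By~\eqref{eq:Gamma} there is $c\approx1$ such that the points
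\[
q_i:=c^{-1}\nabla\Phi_0(x_0)^{-\mathsf T}\nabla\hat f_i(x_0),\qquad i\in A,
\]
have mutual distances $\sigma_{ij}$. Add a suitable $V$-valued term of second order to the map $x\mapsto\nabla\Phi_0(x_0)(x-x_0)$. This gives a smooth chart $\kappa$ near $x_0$ with
\[
\nabla\kappa(x_0)=\nabla\Phi_0(x_0),\qquad\hat f_{ij}=c(q_i-q_j)\cdot\kappa\quad\text{for }i,j\in A.
\]
It maps $\Sigma$ to the model cone $\Sigma^A$. In this chart, the principal part of~\eqref{eq:DN} at $(x_0,0)$ is exactly $\mathcal L^A$.

Given $\varepsilon>0$, cover $\Sigma$ by finitely many such charts $\kappa_\nu$. We take them to be defined on balls whose closures meet only the phases in $A_\nu$, and on which the principal coefficients at $t=0$ oscillate by at most $\varepsilon$. By Besicovitch's theorem, the overlap can be bounded in terms of $d$. Choose cutoffs $\phi_\nu,\tilde\phi_\nu$ in these balls, with values in $[0,1]$, such that $\sum_\nu\phi_\nu=1$ near $\Sigma$ and $\tilde\phi_\nu=1$ on $\operatorname{supp}\phi_\nu$. Let $\mathcal R_\nu$ be the right inverse from Proposition~\ref{prop:linear}, transferred by $\kappa_\nu$, and set
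\[
\mathcal Ry:=\sum_\nu\tilde\phi_\nu\,\mathcal R_\nu(\phi_\nu y),\qquad y\in Y .
\]

For small $T$, the weights $\rho$ of $\Sigma$ and of the model cone are comparable on each ball. Every term in which a derivative falls on a cutoff, or on $\nabla\kappa_\nu$, is of lower order. By (Z2) and (Z3), such terms have norm $o(1)$ as $T\to0$, for fixed $\varepsilon$. By (Z2), the differences between the actual and the frozen coefficients contribute at most $C\varepsilon+o(1)$. Hence, with $C_2$ and $C$ independent of $\varepsilon$,
\begin{equation}\label{eq:param}
\|\mathcal R\|\le C_2+o(1),\qquad\|\mathrm d\cN(U,p)\mathcal R-\mathrm{Id}\|\le C\varepsilon+o(1),
\end{equation}
uniformly for $(U,p)$ in the ball of radius $4C_1C_2$.

\textit{Step 4: The fixed point.}
Choose first $\varepsilon$ and then $T$ so small that the two norms in~\eqref{eq:param} are at most $2C_2$ and $\frac12$. Then $y\mapsto y-\cN(\mathcal Ry)$ is a contraction of the closed ball of radius $2C_1$ in $Y$. Its fixed point gives $(U,p)=\mathcal Ry$ with $\cN(U,p)=0$.

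For small $T$, the maps $\Phi(\cdot,t)$ are diffeomorphisms, being $C^1$-close to $\Phi_0$. They equal the identity outside a fixed ball. The equation $\cN=0$ says that~\eqref{eq:MCF} and~\eqref{eq:Gamma} hold. The bounds~\eqref{eq:strong} follow from $\Phi-\mathrm{id}\in Z^1$, because $t^2\partial_t^2=D^2-D$ and because $D\Phi$ and $D^2\Phi$ vanish at $t=0$. We have constructed a strong solution.

\textit{Step 5: Strong solutions are BV solutions.}
For any strong solution, \eqref{eq:transport} holds with $V_{ij}=B\cdot N_{ij}$. Put $H=V_{ij}N_{ij}$. For vector fields which vanish near $S(t)$, identity~\eqref{eq:firstvar} follows from the divergence theorem on each sheet, \eqref{eq:MCF}, and~\eqref{eq:Herring}. It extends to all vector fields by a cutoff argument, since $\cH(\Sigma\cap\{\delta_4<r\})\lesssim r^2$. Testing with $B$ gives
\[
\frac{\mathrm d}{\mathrm dt}E[\bar\chi]=-\int V_{ij}^2\dd\mu^{\bar\chi}\qquad\text{for }t>0.
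\]
The energy is continuous on $[0,T]$ because $\nabla\Phi$ is. So~\eqref{eq:Lambda} holds with equality, with $E_0=E[\bar\chi(0)]$ and $\cV'=0$. \qed

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

\bibitem{Angenent} S.~Angenent. Nonlinear analytic semiflows. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115, 1990.

\bibitem{Brakke} K.~Brakke. \emph{The Motion of a Surface by its Mean Curvature}. Princeton University Press, 1978.

\bibitem{BR} L.~Bronsard and F.~Reitich. On three-phase boundary motion and the singular limit of a vector-valued Ginzburg--Landau equation. \emph{Arch. Ration. Mech. Anal.} 124, 1993.

\bibitem{CMS} F.~Cavalletti, A.~Mondino, and D.~Semola. Quantitative Obata's theorem. \emph{Anal. PDE} 16, 2023. arXiv:1910.06637.

\bibitem{CES} M.~Colombo, N.~Edelen, and L.~Spolaor. The singular set of minimal surfaces near polyhedral cones. \emph{J. Differential Geom.} 120, 2022.

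\bibitem{DGK} D.~Depner, H.~Garcke, and Y.~Kohsaka. Mean curvature flow with triple junctions in higher space dimensions. \emph{Arch. Ration. Mech. Anal.} 211, 2014.

\bibitem{FHLS} J.~Fischer, S.~Hensel, T.~Laux, and T.~M. Simon. The local structure of the energy landscape in multiphase mean curvature flow: Weak-strong uniqueness and stability of evolutions. arXiv:2003.05478.

\bibitem{FHMM} J.~Fischer, S.~Hensel, A.~Marveggio, and M.~Moser. Stability of multiphase mean curvature flow beyond circular topology changes. arXiv:2404.02884.

\bibitem{Freire} A.~Freire. Mean curvature motion of triple junctions of graphs in two dimensions. \emph{Comm. Partial Differential Equations} 35, 2010.

\bibitem{HL} S.~Hensel and T.~Laux. Weak-strong uniqueness for the mean curvature flow of double bubbles. arXiv:2108.01733.

\bibitem{HL2} S.~Hensel and T.~Laux. A new varifold solution concept for mean curvature flow: Convergence of the Allen--Cahn equation and weak-strong uniqueness. arXiv:2109.04233.

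\bibitem{KT} L.~Kim and Y.~Tonegawa. On the mean curvature flow of grain boundaries. \emph{Ann. Inst. Fourier} 67, 2017.

\bibitem{LSU} O.~A. Ladyzhenskaya, V.~A. Solonnikov, and N.~N. Ural'tseva. \emph{Linear and Quasi-linear Equations of Parabolic Type}. American Mathematical Society, 1968.

\bibitem{LO} T.~Laux and F.~Otto. Convergence of the thresholding scheme for multi-phase mean-curvature flow. \emph{Calc. Var. Partial Differential Equations} 55, 2016.

\bibitem{LT} T.~Laux and K.~Takasao. Convergence of a vector-valued Allen--Cahn system to Brakke's multiphase mean curvature flow. arXiv:2608.26842.

\bibitem{LM} G.~Lawlor and F.~Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. \emph{Pacific J. Math.} 166, 1994.

\bibitem{MN} E.~Milman and J.~Neeman. The Gaussian double-bubble and multi-bubble conjectures. \emph{Ann. of Math.} 195, 2022.

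\bibitem{SW} F.~Schulze and B.~White. A local regularity theorem for mean curvature flow with triple edges. \emph{J. Reine Angew. Math.} 758, 2020.

\bibitem{Serra} J.~Serra. Regularity for fully nonlinear nonlocal parabolic equations with rough kernels. \emph{Calc. Var. Partial Differential Equations} 54, 2015.

\bibitem{Simon} L.~Simon. Schauder estimates by scaling. \emph{Calc. Var. Partial Differential Equations} 5, 1997.

\bibitem{ST} S.~Stuvard and Y.~Tonegawa. On the existence of canonical multi-phase Brakke flows. arXiv:2109.14415.

\bibitem{Taylor} J.~E. Taylor. The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces. \emph{Ann. of Math.} 103, 1976.

\end{thebibliography}

\end{document}
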